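\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Most Strongly Dissipative H\'enon Maps are Regular or Stochastic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Almost every real quadratic map is either regular or stochastic. We prove that this dichotomy survives in the H\'enon family with probability tending to one as the Jacobian tends to zero. Outside a set of parameters of vanishing measure, the H\'enon map has a single physical measure, either a periodic sink or an SRB measure, and its basin contains almost every point with bounded forward orbit. In this asymptotic sense the Palis conjecture holds for the H\'enon family. The main step is a self-contained parameter exclusion argument, based on finite time critical points, which starts from a typical Collet--Eckmann map instead of a Misiurewicz map.
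\end{abstract}

\section{Introduction}

\subsection{Physical Measures}
The \emph{basin} of an invariant probability $\mu$ of a map $F$ is the set of points $z$ such that $\frac1n\sum_{k<n}\delta_{F^k(z)}\to\mu$. The measure is \emph{physical} if its basin has positive Lebesgue measure. Palis \cite{Pa} conjectured that a typical system has finitely many physical measures, whose basins cover almost every point.

For the quadratic family $g_a(x)=a-x^2$, $a\in[-1/4,2]$, this is a theorem of Lyubich \cite{Ly}. Almost every $g_a$ is either \emph{regular}, meaning that it has a hyperbolic attracting cycle, or \emph{stochastic}, meaning that it has an absolutely continuous invariant probability. The first test case in dimension two is the H\'enon family
\[
H_{a,b}(x,y)=(a-x^2-by,\;x),\qquad b\neq0 .
\]

\subsection{Verifying Hyperbolicity in the H\'enon Family}
Regular parameters persist for small $b$. The difficulty lies with the stochastic ones. Benedicks and Carleson \cite{BC} found, for small $b$, a positive measure set of parameters $a$ near $2$ with a strange attractor. Benedicks and Young \cite{BY} constructed its SRB measure, and Benedicks and Viana \cite{BV} showed that the basin has full measure. Extensions and other proofs are due to Mora and Viana \cite{MV}, Wang and Young \cite{WY}, Takahasi \cite{Ta} and Berger \cite{Be}; see \cite{BeY} for a survey.

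All these arguments start from a \emph{Misiurewicz} map, whose critical point is not recurrent. Such maps form a null set of parameters. In dimension one, Tsujii \cite{Ts} and Gao and Shen \cite{GS} showed that one can start from a map with a recurrent critical point. To our knowledge no such result is available in dimension two, and it was not known what proportion of the stochastic parameters survives when $b\ne0$.

Luzzatto, Veconi and War \cite{LVW} have proposed separating the Benedicks--Carleson argument into independent finite time statements, so that it can be carried to new situations. They treat its first ingredient, the most contracted direction.

\subsection{Goals of this paper}
We show that \emph{asymptotically all} stochastic parameters survive. To do so we give a complete parameter exclusion argument in finite time terms.

Binding periods, approximate critical points and the use of the small determinant to count them come from \cite{BC}. Essential returns and the nested covering of the excluded parameters follow the one-dimensional arguments of \cite{Ts,GS}. Two features keep the proof short. First, we control \emph{all} finite time critical points, whether or not they lie on the attractor, so no global geometric structure has to be maintained. Second, we never continue a critical point through an interval of parameters, and only compare two excluded parameters with each other. The SRB measure is then supplied by a theorem of Burguet \cite{Bu}.

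\section{Definitions and Statements of Results}

\subsection{Regular and Stochastic H\'enon-like Maps}
Let $\mathbb B=[-3,3]\times[-1,1]$. Fix a number $q\ge3$ and a bounded subset $\mathcal R$ of $C^\infty([-1,3]\times\mathbb B,\mathbb R^2)$.

\begin{definition}
A family $F_a(x,y)=(a-x^2,0)+R(a,x,y)$ is \emph{$\eta$-H\'enon-like} if $R\in\mathcal R$, $\|R\|_{C^2}\le\eta$, each $F_a$ is injective, and $|\det DF_a|\ge\eta^q$.
\end{definition}

An \emph{SRB measure} is an invariant probability with a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds.

\begin{definition}
Let $K^+$ be the set of points whose forward orbit stays in $\mathbb B$. The map $F_a$ is \emph{regular} if one hyperbolic periodic sink attracts almost every point of $K^+$. It is \emph{stochastic} if the basin of one ergodic hyperbolic SRB measure contains almost every point of $K^+$. For $H_{a,b}$ we take $K^+$ to be the set of points of $\mathbb R^2$ with bounded forward orbit. A map has \emph{the same type} as $g_a$ if both are regular or both are stochastic.
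\end{definition}

\subsection{Statement of Results}
Below, measure means outer Lebesgue measure.

\begin{mainthm}\label{thmA}
\begin{enumerate}
\item The measure of the set of $a\in[-1/4,2]$ for which $H_{a,b}$ does not have the same type as $g_a$ tends to $0$ as $b\to0$.
\item For almost every $a\in[-1/4,2]$ there is $\gamma>0$ such that, for all small $s$, the set of $b\in[-s,s]$ for which $H_{a,b}$ does not have the same type as $g_a$ has measure at most $s^{1+\gamma}$.
\end{enumerate}
\end{mainthm}

This is a consequence of the following statement.

\begin{mainthm}\label{thmB}
There are measurable sets $E_1,E_2,\dots$, which cover almost all of $[-1/4,2]$, and constants $\eta_i,\gamma_i>0$, with the following property. For every $\eta$-H\'enon-like family with $\eta<\eta_i$, the set of $a\in E_i$ for which $F_a$ does not have the same type as $g_a$ has measure at most $\eta^{\gamma_i}$.
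\end{mainthm}

\begin{remark}
In particular, coexistence of sinks, the Newhouse phenomenon, and non-statistical behaviour on a set of positive area all occur with probability tending to zero as $b\to0$. The exceptional set is not empty, since Benedicks--Carleson parameters are accumulated by parameters with infinitely many sinks \cite{Ur}.
\end{remark}

\begin{remark}
The Palis conjecture for a fixed $b\neq0$ would require almost every $a$ to have finitely many physical measures. We do not prove this. Our argument also needs strong dissipation and bounded derivatives, so it does not cover the Standard and Lorenz-like maps discussed in \cite{LVW}.
\end{remark}

\subsection{Overview of the Proof}
Section \ref{sec:prelim} collects the one-dimensional input. In Section \ref{sec:crit} we define critical points of order $m$ and the single condition imposed on parameters. In Section \ref{sec:bind} we show that, under this condition, an orbit recovers the derivative it loses near $\{x=0\}$. In Section \ref{sec:excl} we show that the parameters which first violate the condition at time $n$ have exponentially small measure. In Section \ref{sec:phys} we deduce that almost every point has a positive exponent, prove that the SRB measure is unique, and conclude.

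\section{Preliminaries}\label{sec:prelim}

\subsection{Typical quadratic maps}
Call $a\in(-1/4,2)$ \emph{typical} if $g_a$ is stochastic, has an infinite critical orbit, and satisfies
\begin{equation}\label{eq:CE}
\liminf_{n}\frac1n\log|Dg_a^n(a)|>0,\qquad
\lim_{\theta\to0}\limsup_n\frac1n\sum_{j<n}\log^+\frac{\theta}{|Dg_a(g_a^j(a))|}=0 .
\end{equation}
Almost every non-regular parameter is typical. Indeed, the first condition is proved in \cite{AM1}. By \cite{AM2}, for almost every such $a$ the critical value is generic for the absolutely continuous invariant measure $\nu$ and has exponent $\int\log|Dg_a|\,d\nu$. Comparing the Birkhoff averages of $\log|Dg_a|$ with those of the continuous function $\log\max\{|Dg_a|,\theta\}$ gives the second condition.

Until Section \ref{sec:end} we fix a typical parameter $a_*$ and write $g=g_{a_*}$. By \eqref{eq:CE}, for every $\eps>0$,
\begin{equation}\label{eq:slow}
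|Dg(g^j(a_*))|\ge c_\eps e^{-\eps j}\qquad(j\ge0).
\end{equation}
Choose $r>1/2$ with $g([-r,r])\subset(-r,r)$. This interval lies in the Julia set of $g$. We use three known facts.

\begin{itemize}
\item[(Q1)] The sum $T=\sum_{j\ge0}1/Dg^j(a_*)$ is not zero \cite{Le,Av}.
\item[(Q2)] There are $\lambda,c,C>0$ such that $|Dg^n(x)|\ge ce^{4\lambda n}$ for $x=a_*$ and for every $x\in g^{-n}(0)$. Moreover, for every complex disc $\mathbb D$ of radius $c$ centred on the Julia set, the components of $g^{-n}(\mathbb D)$ have diameter at most $Ce^{-4\lambda n}$ \cite{GrS,PRS}.
\item[(Q3)] There is a cycle $\Lambda$ of disjoint compact intervals, with endpoints on the critical orbit, such that every interval in $[-r,r]$ has an iterate containing a component of $\Lambda$. Moreover $\Lambda=\bigcap_ng^n(\mathcal N)$ for a compact neighbourhood $\mathcal N$ with $g(\mathcal N)\subset\operatorname{int}\mathcal N$. This is the dynamical core of the last renormalization; see \cite[Chapter III]{MS}.
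\end{itemize}

\subsection{Constants and notation}
The letters $C,c$ denote positive constants which depend only on $a_*,q,\mathcal R$ and may change from line to line. Subscripts indicate further dependence. We choose, in this order,
\[
\eps,\quad\rho,\quad D_*,\quad\theta,\quad U,\quad\eta .
\]
Here $D_*$ is a large integer, $U$ is a small open interval around $a_*$, and the other four are small numbers. Each is chosen in terms of the preceding ones. Put
\[
M=10,\qquad A=\lceil(\log1/\eta)^{2/3}\rceil,\qquad m(n)=\lceil n/A\rceil .
\]
Thus $A$ is as large as we like, and $\eta\le e^{-LA}$ for any given constant $L$.

For $a\in U$ the map $F=F_a$ sends $Q=[-r,r]\times[-1,1]$ into $\{|y|\le\eta\}$, at distance at least $c$ from $\partial Q$. The first and second derivatives of $(a,z)\mapsto F_a(z)$ are bounded by $M$. The second row, the second column and the determinant of $DF$ are $O(\eta)$ in the $C^1$ norm.

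For an orbit $z_j=(x_j,y_j)$ in $Q$ with vectors $v_{j+1}=DF(z_j)v_j\ne0$, write
\[
\ell_j=|v_{j+1}|/|v_j|,\qquad B(j,k)=DF^{k-j}(z_j).
\]
A vector is \emph{flat} if its slope is at most $\sqrt\eta$ in absolute value. If $\ell_j$ is bounded below independently of $\eta$, then $v_{j+1}$ is flat. For two orbits of $F$ we have the identity
\begin{equation}\label{eq:duh}
B'(j,k)-B(j,k)=\sum_{i=j}^{k-1}B(i+1,k)\,[DF(z_i')-DF(z_i)]\,B'(j,i).
\end{equation}

\subsection{A priori bounds}

\begin{lemma}\label{lem:lin}
For $j\le k$,
\[
\|B(j,k)\|\le\frac{|v_k|}{|v_j|}\Big(1+M\sum_{i=j}^{k-1}\frac{(C\eta)^{i-j}|v_j|^2}{|v_i||v_{i+1}|}+\frac{(C\eta)^{k-j}|v_j|^2}{|v_k|^2}\Big).
\]
\end{lemma}
\begin{proof}
For a unit vector $\xi$ write $B(j,i)\xi=\alpha_iv_i+n_i$ with $n_i\perp v_i$. Comparing areas gives $|n_i|\le(C\eta)^{i-j}|v_j|/|v_i|$. Also $|\alpha_j|\le1/|v_j|$ and $|\alpha_{i+1}-\alpha_i|\le M|n_i|/|v_{i+1}|$.
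\end{proof}

\begin{lemma}\label{lem:out}
There is $\kappa_0\in(0,1)$, depending only on $a_*$, such that $|Dg^n(a_*)|\ge\kappa_0e^{2\lambda n}$ and the following holds for each small $\rho$, once $U$ and $\eta$ are small enough. If $v_0$ is flat and $\ell_j\ge\rho$ for $0\le j<n$, then $|v_n|\ge c_\rho e^{2\lambda n}|v_0|$. If in addition $\ell_n<\rho$, then $|v_n|\ge\kappa_0e^{2\lambda n}|v_0|$.
\end{lemma}
\begin{proof}
Consider first an orbit of $g$ with $|g^j(x)|\ge\rho/4$ for $j<n$. By (Q2), and by continuity for small $n$, there is a radius depending on $\rho$ such that all pullbacks of discs of that radius have diameter less than $\rho/4$. The pullback along the orbit is therefore univalent. Cauchy's estimate gives $|Dg^n(x)|\ge c_\rho e^{4\lambda n}$.

Suppose also that $|g^n(x)|\le\rho$, and pull back the disc of radius $2\rho$ about $0$. If the $k$-th pullback contained $0$, for some $k\ge 1$, then $|g^k(0)|\le2\rho$, so $e^{-2\lambda k}\le C\rho$ by \eqref{eq:slow}. By (Q2) that pullback would have diameter at most $C\rho^2<\rho/4$, which is impossible. So the pullback is univalent. Koebe's theorem and (Q2) give $|Dg^n(x)|\ge ce^{4\lambda n}$, with $c$ independent of $\rho$.

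Choose $N$ with $c_\rho e^{4\lambda N}\ge2e^{2\lambda N}$. The vectors $v_j$ in the statement are flat, so $\ell_j=2|x_j|+O(\sqrt\eta)$. By continuity, both one-dimensional bounds hold for $F$ up to a factor $2$ when $n\le N$. In general, cut the orbit into blocks of length $N$ followed by one shorter block.
\end{proof}

From now on $\kappa=\kappa_0/20$. We will use the lemma with the thresholds $\rho$ and $\theta^2$.

\section{Finite Time Critical Points}\label{sec:crit}

\subsection{The future of a point}
Let $e_1,e_2$ be the standard basis. For $\zeta\in Q$ put
\[
w_k=DF^k(\zeta)e_1,\qquad s_k=\langle DF^k(\zeta)e_2,w_k\rangle/|w_k|^2 .
\]
We say that $\zeta$ is \emph{$(m,\kappa')$-expanding} if $|w_k|\ge\kappa'$ for all $k\le m$. The vector $(-s_k,1)$ is a convenient substitute for the most contracted direction of \cite{BC,LVW}.

\begin{lemma}\label{lem:fut}
Suppose $\zeta$ is $(m,\kappa/4)$-expanding. Then for $1\le k\le m$ we have $|DF^ke_2-s_kw_k|\le(C\eta)^k$. The function $s_k$ and its first derivatives in $(a,\zeta)$ are $O(\eta)$. For $1\le k<m$, the function $s_{k+1}-s_k$ and its first derivatives are at most $(C\eta)^k$.
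\end{lemma}
\begin{proof}
Let $w^\perp$ denote the rotation of $w$ by $\pi/2$. Then
\[
n_k:=DF^ke_2-s_kw_k=\det(DF^k)\,\frac{w_k^\perp}{|w_k|^2},\qquad
s_{k+1}-s_k=\frac{\langle DF(F^k\zeta)n_k,w_{k+1}\rangle}{|w_{k+1}|^2}.
\]
The determinant and its derivatives are at most $(C\eta)^k$. The other factors and their derivatives are at most $C^k$. Finally $s_1$ is $O(\eta)$ in $C^1$, because $DFe_2$ is.
\end{proof}

Given $z_0=(x,y)$ and $v_0=(1,\sigma)$ with $|\sigma|\le1$, write $v_1=(v^1,v^2)$ and define
\[
\Delta_k(a,z_0,\sigma)=v^1+v^2s_k(z_1).
\]
This quantity replaces $Dg(x)$. If $z_1$ is $(m,\kappa/4)$-expanding and $w_k=DF^k(z_1)e_1$, then Lemma \ref{lem:fut} gives, for $0\le j\le k\le m$,
\begin{equation}\label{eq:Delta}
\Delta_k=-2x+O_{C^1}(\eta),\qquad|\Delta_k-\Delta_j|\le(C\eta)^{j+1},\qquad|v_{k+1}-\Delta_kw_k|\le(C\eta)^{k+1}.
\end{equation}

\subsection{The past of a point}
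Let $m\ge1$. A segment $(z_j,v_j)_{-m\le j\le0}$ in $Q$ is \emph{$\kappa'$-regular} if $|v_0|\ge\kappa'|v_j|$ for all $j$. Then $v_0$ is flat, and we denote its slope by $\sigma_0$. The segment is determined, up to scale, by its initial data $X=(a,z_{-m},v_{-m}/|v_{-m}|)$. When two segments are compared, $\delta$ denotes the difference of corresponding quantities.

\begin{lemma}\label{lem:past}
If a segment is $\kappa/2$-regular and a second segment in $Q$ satisfies $|\delta X|\le C^{-m}$, then
\[
|\delta y_0|+|\delta\sigma_0|\le C\eta\,(|\delta x_0|+|\delta a|)+(C\eta)^m|\delta X| .
\]
\end{lemma}
\begin{proof}
Normalize so that $|v_0|=1$ and $|v'_{-m}|=|v_{-m}|$. Then $M^{-j}\le|v_{-j}|\le2/\kappa$. We have $\delta z_{j+1}=P_j\delta z_j+O(|\delta a|)$, where $P_j$ is the average of $DF_a$ over $[z_j,z_j']$. Note that $|\det P_j|\le C\eta$. Define $u_{-m}=v_{-m}$ and $u_{j+1}=P_ju_j$. Both $u_j$ and $v_j'$ are within $C^m|\delta X|$ of $v_j$, so their norms are within a factor $2$ of $|v_j|$.

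Since $u_{j+1}\wedge\delta z_{j+1}=\det P_j\,(u_j\wedge\delta z_j)+O(|\delta a|)$, we get
\[
|u_{-j}\wedge\delta z_{-j}|\le C(C\eta)^{m-j}|\delta X|+C|\delta a| .
\]
Write $\delta z_j=\alpha_ju_j+n_j$ with $n_j\perp u_j$. The last inequality bounds $n_j$. Also $|\alpha_0|\le2|\delta z_0|$ and $|\alpha_{j+1}-\alpha_j|\le C(|n_j|+|\delta a|)/|u_{j+1}|$. Summing backwards from time $0$,
\begin{equation}\label{eq:back}
|\delta z_{-j}|\le C^j\big(|\delta z_0|+|\delta a|+(C\eta)^{m-j}|\delta X|\big),\qquad1\le j\le m .
\end{equation}
The second row of $DF$ is $O(\eta)$ in $C^1$. Hence
\[
|v_{j+1}\wedge v_{j+1}'|\le C\eta\,\big(|v_j\wedge v_j'|+|\delta z_j|+|\delta a|\big).
\]
Iterating this and using \eqref{eq:back} gives $|\delta\sigma_0|\le C\eta(|\delta z_0|+|\delta a|)+(C\eta)^m|\delta X|$. The same bound holds for $|\delta y_0|\le\eta(|\delta z_{-1}|+|\delta a|)$. Now absorb the term $C\eta|\delta y_0|$.
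\end{proof}

\begin{lemma}\label{lem:curve}
Suppose $(z_j,v_j)_{-m\le j\le0}$ is a $\kappa$-regular segment in $F(Q)$ and $z_1$ is $(m,\kappa)$-expanding. Let $\gamma$ be the image under $F^m$ of the straight segment of radius $C^{-m}$ through $z_{-m}$ in the direction $v_{-m}$. Then $\gamma$ is a graph with flat tangents over an interval containing $\{|x-x_0|\le C_1^{-m}\}$, for a constant $C_1$. Its points, with their tangent vectors, have $\kappa/2$-regular pasts and $(m,\kappa/2)$-expanding images. Along $\gamma$ we have $-3\le d\Delta_m/dx\le-1$.
\end{lemma}
\begin{proof}
The points and vectors involved are $C^m$-Lipschitz functions of the initial point, so regularity and expansion persist with $\kappa/2$. Hence $\gamma$ has flat tangents, and $x$ moves at speed at least $\kappa/4$. Lemma \ref{lem:past} then gives $|d\sigma/dx|\le1$, and we conclude by \eqref{eq:Delta}.
\end{proof}

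\subsection{Critical points and good parameters}

\begin{definition}
A point $z_0$ is \emph{$m$-critical} for $F_a$ if it ends a $\kappa/2$-regular segment $(z_j,v_j)_{-m\le j\le0}$ in $Q$, the point $z_1$ is $(m,\kappa/2)$-expanding, and $|\Delta_m(a,z_0,\sigma_0)|\le\eta^{m/2}$.
\end{definition}

By \eqref{eq:Delta}, such a point has $|x_0|\le\sqrt\eta$ and is $m'$-critical for all $1\le m'\le m$.

\begin{lemma}\label{lem:label}
The pairs $(a,z)$ with $a\in U$ and $z$ $m$-critical for $F_a$ can be given at most $C^m$ \emph{labels}, so that two pairs with the same label satisfy
\[
|z'-z|\le|\delta a|+2\eta^{m/2},\qquad F_{a'}(z')-F_a(z)=\delta a\,e_1+O\big(\sqrt\eta\,(|\delta a|+\eta^{m/2})\big).
\]
\end{lemma}
\begin{proof}
Choose a past for each pair. Divide the space of initial data $X$ into $C^m$ cells, and use the cell as the label. If the cells are small enough, Lemma \ref{lem:past} applies to two pairs with the same label, and \eqref{eq:Delta} holds on the straight segment between $(a,z,\sigma)$ and $(a',z',\sigma')$. Thus $2|\delta x|\le2\eta^{m/2}+C\eta(|\delta z|+|\delta\sigma|+|\delta a|)$. Together with Lemma \ref{lem:past}, this gives the first bound. The second follows because $|x|,|x'|\le\sqrt\eta$.
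\end{proof}

For a critical point $z$ consider the orbit of the critical value $\zeta_0=F(z)$, with the vectors $w_k=DF^k(\zeta_0)e_1$. Put $S_k(z)=\sum_{j<k}\log^+(\theta/\ell_j)$. The set of parameters which are \emph{good up to time $n$} is
\[
G_n=\{a\in U:\ S_k(z)\le\eps k\text{ for all }1\le k\le n\text{ and all }m(k)\text{-critical }z\}.
\]
We write $G_\infty=\bigcap_nG_n$.

\begin{lemma}\label{lem:growth}
Let $a\in G_n$ and let $z$ be $m(n)$-critical. Along the orbit of $\zeta_0$, for $0\le j\le k\le n$,
\[
|w_k|\ge4\kappa e^{\lambda k},\qquad
\ell_j\ge C_\eps^{-1}e^{-2\eps j}\ \ (j<n),\qquad
\|B(j,k)\|\le C_\eps e^{2\eps j}\,\frac{|w_k|}{|w_j|}.
\]
\end{lemma}
\begin{proof}
Let $N_0$ be large in terms of $\theta$. For times up to $N_0$, the first two bounds follow by continuity from those for $g$, since $U$ and $\eta$ are chosen after $\theta$. For $j\ge N_0$ we have $\ell_j\ge\theta e^{-\eps(j+1)}\ge e^{-2\eps j}$.

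To bound $|w_k|$ for $k>N_0$, call $j$ bad if $\ell_j<\theta^2$. In a maximal run of steps which are not bad, the first step has $\ell_j\ge\theta^2$ and produces a flat vector. Lemma \ref{lem:out}, with threshold $\theta^2$, applies to the rest of the run. Hence
\[
|w_k|\ge c_\theta e^{2\lambda k}\prod_{j<k\text{ bad}}\big(\ell_j\theta^2\kappa_0e^{-4\lambda}\big)\ge c_\theta e^{2\lambda k-5S_k}\ge e^{\lambda k}.
\]
Here we used that $\log(\theta/\ell_j)\ge\log(1/\theta)$ for bad $j$.

For the last bound use Lemma \ref{lem:lin}. The term $i=j$ equals $M/\ell_j$. Since $|w_i|/|w_j|\ge\theta^{i-j}e^{-\eps i}$ and $\eta$ is chosen after $\theta$, the remaining terms add up to at most $Ce^{2\eps j}$.
\end{proof}

Let $E$ be the set of $a\in U$ such that
\begin{equation}\label{eq:E}
\sum_{j<k}\log^+\big(\theta/|Dg_a(g_a^j(a))|\big)\le\eps k/2\qquad\text{for all }k\ge1 .
\end{equation}
By \eqref{eq:CE}, $a_*\in E$ when $\theta$ is small. The set $E$ does not depend on the H\'enon-like family.

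\begin{lemma}\label{lem:start}
We have $E\subset G_n$ for $n\le c\log(1/\eta)$.
\end{lemma}
\begin{proof}
A critical value is $O(\eta)$-close to $(a,0)$. For $j<n$ and $c$ small, its $j$-th image is $\eta^{3/4}$-close to $(g_a^j(a),0)$. By \eqref{eq:E}, $|Dg_a(g_a^j(a))|\ge\theta e^{-\eps n}\ge\eta^{1/4}$. By induction $w_j$ is flat and $\ell_j=|Dg_a(g_a^j(a))|(1+O(\sqrt\eta))$. So $S_k\le\eps k/2+Ck\sqrt\eta\le\eps k$.
\end{proof}

\section{Binding}\label{sec:bind}

\subsection{A single return}

\begin{proposition}\label{prop:bind}
Let $a\in G_N$, with $N$ large in terms of $\rho$. Let $(z_j,v_j)_{j\ge-m(N)}$ be an orbit in $F(Q)$ which is $\kappa$-regular on $[-m(N),0]$ and has $\ell_0<\rho$. Then there are a number $d=e^{-D}\le2\rho$, an integer $m\le1+CD/A$ with $\eta^{m/2}\le d^2$, and an $m$-critical point $\tilde z$ with $|x_0-\tilde x|\le d$, such that one of the following holds.
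\begin{itemize}
\item[\rm(U)] $D=\lambda N/2$, $m=m(N)\le cN$, the point $z_1$ is $(cN,\kappa)$-expanding, and $|\Delta_m(a,z_0,\sigma_0)|\le d$.
\item[\rm(R)] $D<\lambda N/2$, and there are an integer $p\in[cD,2D/\lambda]$ and numbers $1=W_0,\dots,W_p$ such that, for $0\le i\le k\le p$,
\begin{gather}
\kappa\le W_i\le W_p,\qquad W_{i-1}\le d^{-1/50}W_i\ \ (i\ge1),\qquad d^{-1/2}\le dW_p\le Md^{-3/5},\label{eq:R1}\\
|v_{i+1}|\le(2dW_i+1)|v_0|,\qquad|v_{p+1}|\ge\tfrac14dW_p|v_0|,\label{eq:R2}\\
\|B(i+1,k+1)\|\le d^{-1/50}W_k/W_i .\label{eq:R3}
\end{gather}
\end{itemize}
\end{proposition}

We call $D$ the \emph{depth}, and say that the return is \emph{unresolved} in case (U) and \emph{resolved} in case (R).

\begin{proof}
Normalize $v_0=(1,\sigma_0)$, and write $\Delta_m$ for $\Delta_m(a,z_0,\sigma_0)$.

\emph{Step 1: the critical point.} Let $C_2\ge C_1$ be a large constant, and consider the property
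\begin{equation}\label{eq:ind}
z_1\text{ is }(m,\kappa)\text{-expanding and }|\Delta_m|\le C_2^{-m}.
\end{equation}
It holds for $m=1$, since $x_1$ is close to $a_*$ and $|\Delta_1|\le2\rho$.

Suppose it holds for some $m\le m(N)$. By Lemma \ref{lem:curve}, $\Delta_m$ vanishes at a point $\tilde z\in\gamma$ with $|x_0-\tilde x|\le|\Delta_m|$, and $\tilde z$ is $m$-critical. Lemma \ref{lem:growth} applies to $\tilde z$ up to time $n_m=\min\{Am,N\}$. By the Lipschitz bound,
\begin{equation}\label{eq:crude}
z_1\text{ is }(k,\kappa)\text{-expanding whenever }k\le n_m\text{ and }C^k|\Delta_m|\le\kappa .
\end{equation}
Put $\tau_m=e^{-\lambda n_m/2}$. If $m<m(N)$ and $|\Delta_m|\le\tau_m$, then \eqref{eq:crude} applies with $k=m+1$. Moreover $|\Delta_{m+1}|\le2\tau_m\le C_2^{-m-1}$ by \eqref{eq:Delta}. So \eqref{eq:ind} holds for $m+1$.

Stop at the first $m$ for which $|\Delta_m|>\tau_m$ or $m=m(N)$, and put $d=\max\{|\Delta_m|,\tau_m\}$. Then $d\le2\rho$. If $m\ge2$ then $d\le2\tau_{m-1}$, which gives $m\le1+CD/A$. Also $D\le\lambda Am/2$, which gives $\eta^{m/2}\le d^2$. If $|\Delta_m|\le\tau_m$, then (U) holds by \eqref{eq:crude}. From now on assume $d=|\Delta_m|>\tau_m$, so that $2D/\lambda<n_m$.

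\emph{Step 2: the bound period.} Let $\tilde\zeta_i$ and $\tilde B(j,k)$ refer to the orbit of $\tilde\zeta_0=F(\tilde z)$, and put $W_i=|DF^i(\tilde\zeta_0)e_1|$. Let $p$ be the first integer with
\[
W_p\ge d^{-3/2}e^{\lambda p/20}.
\]
Lemma \ref{lem:growth} gives $p\le2D/\lambda$, and $W_p\le M^p$ gives $p\ge cD\ge m$. By minimality, $W_i\le W_p\le Md^{-8/5}$. Put $K_j=C_\eps e^{2\eps j}$, as in Lemma \ref{lem:growth}. If $\eps\le\lambda/400$ and $\rho$ is small, then $2K_j\le d^{-1/50}$ for $j\le p$. This proves \eqref{eq:R1}.

\emph{Step 3: distortion.} Let $z'$ be any point of the arc of $\gamma$ between $\tilde z$ and $z_0$. Let $\zeta_i'$, $w_i'$ and $B'(j,k)$ refer to the orbit of $F(z')$. We claim that
\begin{equation}\label{eq:dist}
\|B'(j,k)-\tilde B(j,k)\|\le d^{1/4}K_jW_k/W_j\qquad(0\le j\le k\le p).
\end{equation}
For $j=0$ this implies $W_k/2\le|w_k'|\le3W_k/2$.

Assume the claim for all indices less than $k$. On the arc, $|\Delta_m|\le d$ by monotonicity. So, by \eqref{eq:Delta}, the tangent vector $(1,\sigma)$ at $z'$ satisfies
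\begin{equation}\label{eq:tang}
|DF^{i+1}(z')(1,\sigma)|\le2dW_i+(C\eta)^{i+1}\qquad(i<k).
\end{equation}
Integrating along the arc gives $|\zeta_i'-\tilde\zeta_i|\le2d^2W_p+d\le Cd^{2/5}$. By \eqref{eq:duh} and Lemma \ref{lem:growth}, the left side of \eqref{eq:dist} is at most
\[
\sum_{i=j}^{k-1}K_{i+1}\frac{W_k}{W_{i+1}}\cdot Cd^{2/5}\cdot2K_j\frac{W_i}{W_j}
\le Cp\,d^{2/5-1/25}K_j\frac{W_k}{W_j}.
\]
This proves the claim, and \eqref{eq:R3} follows. Estimate \eqref{eq:tang} now holds for all $i\le p$, which gives the first part of \eqref{eq:R2}. Finally $|\Delta_p-\Delta_m|\le d^2$, since $p\ge m$. So \eqref{eq:Delta} gives the second part.
\end{proof}

\subsection{Itineraries}
Let $a\in G_N$, where $N=\infty$ is allowed. Consider an orbit starting in $F(Q)$ with $v_0=e_1$ and $\ell_0\ge\rho$. Its \emph{itinerary} is defined as follows. Time $0$ is \emph{free}. If $f$ is free and $\ell_f\ge\rho$, then $f'=f+1$ is free, and we put $d_f=\rho$. If $f$ is free and $\ell_f<\rho$, we call $f$ a \emph{return}. We then apply Proposition \ref{prop:bind} at time $f$, with $\min\{N,Af\}$ in place of $N$, and obtain $d_f=e^{-D_f}$. If the return is resolved, the next free time is $f'=f+p+1$. Otherwise the itinerary \emph{stops}.

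Part (2) of the next lemma shows that the proposition does apply at each return. Put $\chi=\lambda/30$.

\begin{lemma}\label{lem:itin}
\begin{enumerate}
\item If $f\le h$ are free, then $v_h$ is flat and $|v_h|\ge c_\rho e^{\chi(h-f)}|v_f|$. If $f$ is a resolved return, then $|v_{f'}|\ge\frac14d_f^{-1/2}|v_f|$, and $|v_j|\le9|v_{f'}|$ for $f\le j\le f'$.
\item If $t$ is a return, then $|v_t|\ge\kappa|v_j|$ for all $j\le t$. Moreover, for free $f\le t$,
\[
|v_t|\ge\kappa_0e^{\chi(t-f)}|v_f|\prod_{f\le s<t,\ s\text{ a return}}d_s^{-1/3}.
\]
\item If the itinerary stops at a time $t$ with $At\le N$, then $|v_{2t+1}|<\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction along the itinerary. The bounds for a resolved return follow from \eqref{eq:R1} and \eqref{eq:R2}. They imply that $v_{f'}$ is flat. If $s<t$ are consecutive returns, then $e^{\chi(s'-s)}\le d_s^{-1/10}$, and Lemma \ref{lem:out} gives
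\[
|v_t|\ge\kappa_0e^{2\lambda(t-s')}\tfrac14d_s^{-1/2}|v_s|\ge e^{\chi(t-s)}d_s^{-1/3}|v_s| .
\]
Parts (1) and (2) follow from this, with Lemma \ref{lem:out} applied to the first and last runs of free times.

In part (3) we have $m=t$ and $d_t=e^{-\lambda At/2}$. So \eqref{eq:Delta} gives $|v_{2t+1}|\le M^t\big(M^td_t+(C\eta)^{t+1}\big)<\kappa$.
\end{proof}

\section{Parameter Exclusion}\label{sec:excl}

\begin{proposition}\label{prop:excl}
There are $\gamma,n_0>0$, independent of $\eta$ and of the family, such that $G_{n-1}\setminus G_n$ has measure at most $e^{-\gamma n}$ for all $n\ge n_0$.
\end{proposition}

For each $a\in G_{n-1}\setminus G_n$ choose an $m(n)$-critical point $z$ with $S_n(z)>\eps n$. Let $\zeta_j=(x_j,y_j)$ be the orbit of $F(z)$, with $v_0=e_1$. Lemma \ref{lem:growth} applies to this orbit up to time $n-1$. We consider its itinerary with $N=n-1$, and only the returns $t\le n-1$. By Lemmas \ref{lem:growth} and \ref{lem:itin}(3), an unresolved return has $At>n-1$, and so has depth $\lambda(n-1)/2$.

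For free $f$ write $V_f=|v_f|$, and for a return $t$ put
\[
\Xi_t=\sum_{f<t,\ f\text{ free}}V_f\,d_f^{-11/10}.
\]
A return $t$ is \emph{deep} if $D_t\ge D_*$. It is \emph{essential} if it is deep and $\Xi_t\le V_td_t^{-4/5}$.

\subsection{Essential returns}

\begin{lemma}\label{lem:ess}
The depths of the essential returns add up to at least $c\eps n$.
\end{lemma}
\begin{proof}
We first show this for the deep returns. It is clear if there is an unresolved return. Otherwise, take $\theta\le\min\{\rho,M^{-3D_*/\lambda}\}$. Free times which are not returns contribute nothing to $S_n$. For a resolved return $f$, the product of the $\ell_j$ over $[f,f')$ is at least $1$. Hence
\[
\sum_{f\le j<f'}\log^+(1/\ell_j)\le(f'-f)\log M\le(3D_f/\lambda)\log M .
\]
So this block contributes at most $CD_f$ to $S_n$, and nothing if $D_f<D_*$. Since $S_n>\eps n$, the claim follows.

Now let $t$ be deep but not essential, so that $\Xi_t/V_t>d_t^{-4/5}$. Below, $s$ ranges over returns. By Lemma \ref{lem:itin}, the free times which are not returns contribute at most $C\rho^{-11/10}\le\frac12d_t^{-4/5}$ to $\Xi_t/V_t$. A return $f$ contributes at most
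\[
Ce^{-\chi(t-f')}\,d_f^{-3/5}\prod_{f<s<t}d_s^{1/3}.
\]
The factors $e^{-\chi(t-f')}$ have a bounded sum. So some return $f<t$ satisfies $\frac35D_f\ge\frac45D_t-C+\frac13\sum_{f<s<t}D_s$. As $D_t\ge D_*$, this gives
\[
4D_f\ge5D_t+\sum_{f<s<t}D_s .
\]
In particular $f$ is deep. If $f$ is not essential, repeat the argument with $f$ in place of $t$. We end at an essential return $h$, and by induction $\sum_{h<s\le t}D_s\le4D_h$. Hence the total depth of the deep returns is at most five times that of the essential ones.
\end{proof}

\subsection{Comparing two parameters}
The next lemma shows that $\Xi_t$ controls the nonlinearity up to time $t$.

\begin{lemma}\label{lem:weights}
Let $t$ be a return. The numbers $V_f$ extend to weights $V_k\ge\max\{|v_k|/3,\kappa\}$, $0\le k\le t$, and there are numbers $\Gamma_j$ such that
\[
\|B(j,k)\|\le\Gamma_jV_k\quad(1\le j\le k\le t),\qquad\sum_{j=1}^t\Gamma_jV_{j-1}^2\le C_\rho\,\Xi_t .
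\]
\end{lemma}
\begin{proof}
Let $f<t$ be free. If $f$ is a return, put $Y_j=d_fW_{j-f-1}V_f$ for $f<j\le f'$, and $V_k=\max\{V_f,Y_k\}$ for $f<k<f'$. If not, put $Y_{f'}=V_{f'}$. The lower bound for $V_k$ follows from \eqref{eq:R2} and Lemma \ref{lem:growth}. In both cases, by \eqref{eq:R1}--\eqref{eq:R3}, for $f<j\le k\le f'$,
\begin{equation}\label{eq:block}
\|B(j,k)\|\le4d_f^{-1/50}\frac{V_k}{Y_j},\qquad
\|B(f,k)\|\le4Md_f^{-51/50}\frac{V_k}{V_f},\qquad
\frac{V_{j-1}^2}{Y_j}\le\frac{CV_f}{d_f}.
\end{equation}
By Lemma \ref{lem:itin}(1), $V_k\le C_\rho V_h$ whenever $h$ is free and $k\le h$.

Fix $j\in(f,f']$ and a unit vector $\xi$. At free times $h\ge f'$ write $B(j,h)\xi=\alpha_hv_h+n_h$ with $n_h\perp v_h$. Comparing areas gives $|n_h|\le C_\rho(C\eta)^{h-j}$. By \eqref{eq:block},
\[
|\alpha_{f'}|\le4d_f^{-1/50}/Y_j,\qquad|\alpha_{h'}-\alpha_h|\le4Md_h^{-51/50}|n_h|/V_h .
\]
For $h<k\le h'$ we have $B(j,k)\xi=\alpha_hv_k+B(h,k)n_h$. So the first assertion holds with
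\[
\Gamma_j=C_\rho\Big(\frac{d_f^{-1/50}}{Y_j}+\sum_{j\le h<t,\ h\text{ free}}\frac{(C\eta)^{h-j}d_h^{-51/50}}{V_h}\Big).
\]
Multiply by $V_{j-1}^2$ and sum over $j$. Each block has length at most $C\log(1/d_f)$, so by \eqref{eq:block} the first terms give at most $C_\rho\sum_fV_fd_f^{-11/10}$. The second terms give at most $C_\rho\sum_hV_hd_h^{-51/50}$.
\end{proof}

\begin{lemma}\label{lem:trans}
Let $t$ be an essential return. Then $V_t\ge\max\{1,10/|T|\}$. Let $(a',z')$ be an $m(n)$-critical pair with the same label as $(a,z)$, and let $\zeta_j'$ be the orbit of $F_{a'}(z')$. If $\eta^{m(n)/2}\le|\delta a|\le d_t^{9/10}/V_t$, then
\[
|x_t'-x_t|\ge\tfrac15|T|\,|\delta a|\,V_t .
\]
\end{lemma}
\begin{proof}
Put $\xi_0=\delta\zeta_0$ and $\xi_j=\partial_aF(\zeta_{j-1})\,\delta a$ for $j\ge1$. Then $\xi_j=\delta a\,(e_1+O(\sqrt\eta))$ for all $j$, using Lemma \ref{lem:label} for $j=0$. By Taylor's formula,
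\begin{equation}\label{eq:taylor}
\delta\zeta_k=L_k+\sum_{j=1}^kB(j,k)\omega_j,\qquad L_k=\sum_{j=0}^kB(j,k)\xi_j,\qquad|\omega_j|\le M(|\delta\zeta_{j-1}|+|\delta a|)^2 .
\end{equation}
By Lemma \ref{lem:growth}, $\|B(j,k)\|\le C_\eps e^{-\lambda j/2}|v_k|$. Hence $|L_k|\le C_\eps|\delta a||v_k|$ for $k\le t$.

Choose $k_0=k_0(\eps)$ so that the terms with $j>k_0$ contribute at most $|T||\delta a||v_k|/8$ to $L_k$, and at most $|T|/8$ to the series $T$. We also require $4\kappa e^{\lambda k_0}\ge\max\{1,10/|T|\}$. Since $\rho$ is chosen after $\eps$, Lemma \ref{lem:growth} shows that there are no returns up to time $k_0$. This gives the bound for $V_t$.

For $j\le k_0$, the vector $v_j/Dg^j(a_*)$ is as close to $e_1$ as we like when $U$ and $\eta$ are small. Since $B(j,t)v_j=v_t$, it follows that
\begin{equation}\label{eq:linear}
|L_t-T\,\delta a\,v_t|\le\tfrac12|T|\,|\delta a|\,V_t .
\end{equation}

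Suppose that $|\delta\zeta_j|\le(3C_\eps+1)|\delta a|V_j$ for $j<k$, where $k\le t$. By Lemma \ref{lem:weights}, the nonlinear term in \eqref{eq:taylor} is at most $C_\rho|\delta a|^2\,\Xi_tV_k$. Since $t$ is essential, $|\delta a|\,\Xi_t\le d_t^{1/10}\le e^{-D_*/10}$. For $D_*$ large the nonlinear term is therefore at most $\min\{1,|T|/4\}\,|\delta a|V_k$, and the induction continues. At $k=t$ we combine this bound with \eqref{eq:linear} and the flatness of $v_t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:excl}}
Let $t_1<\dots<t_k$ be the essential returns of $a$. We record the following \emph{data}: the label of $(a,z)$; the times $t_i$; the integers $\hat D_i=\lfloor D_{t_i}\rfloor$ and $\hat V_i=\lfloor\log V_{t_i}\rfloor$; and, for each $i$, the order and the label of the critical point given by Proposition \ref{prop:bind} at time $t_i$.

\emph{Measure of one class.} Let $\mathcal X$ be the set of parameters with given data. Put $r_0=1$ and
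\[
R_i=e^{-9(\hat D_i+1)/10-\hat V_i-1},\qquad r_i=\max\{1,40/|T|\}\,e^{-\hat D_i-\hat V_i}.
\]
Then $r_i\ge e^{-Cn}\ge\eta^{m(n)/2}$. Also $R_1\le r_0$, and since $t_{i+1}$ is essential,
\[
R_{i+1}\le d_{t_{i+1}}^{9/10}/V_{t_{i+1}}\le1/\Xi_{t_{i+1}}\le d_{t_i}/V_{t_i}\le r_i .
\]
For $a,a'\in\mathcal X$, Proposition \ref{prop:bind} and Lemma \ref{lem:label} give $|x_{t_i}'-x_{t_i}|\le4e^{-\hat D_i}+|\delta a|$. Comparing with Lemma \ref{lem:trans}, we see that
\[
|\delta a|\le R_i\quad\Longrightarrow\quad|\delta a|\le r_i .
\]
So the part of $\mathcal X$ in any interval of length $r_{i-1}$ is covered by at most $2r_{i-1}/R_i$ intervals of length $r_i$. By induction, $\mathcal X$ has measure at most
\[
\prod_{i=1}^k\frac{2r_i}{R_i}\le\prod_{i=1}^kCe^{-\hat D_i/10}.
\]

\emph{Number of classes.} There are at most $C^{m(n)}$ labels for $(a,z)$. Given $\hat D_i$, the order of the $i$-th critical point is at most $1+C\hat D_i/A$. So there are at most $Ce^{\hat D_i/40}$ choices for its order and label.

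We have $t_{i+1}-t_i\ge cD_*$, so $k\le1+Cn/D_*$. The sequences $(t_i)$ and $(\hat V_i)$ lie in $[0,3n]$ and are strictly increasing, the second by Lemma \ref{lem:itin}(2). For large $n$ there are thus at most $e^{\beta n}$ choices for them, where $\beta\to0$ as $D_*\to\infty$.

By Lemma \ref{lem:ess}, $\sum_i\hat D_i\ge c\eps n$. Summing over all data, the measure of $G_{n-1}\setminus G_n$ is at most
\[
C^{m(n)}e^{\beta n}e^{-c\eps n/20}\max_{k\ge1}\Big(\sum_{D\ge D_*}Ce^{-D/40}\Big)^k .
\]
For $D_*$, $A$ and $n$ large this is at most $e^{-c\eps n/40}$. \qed

\medskip
Together with Lemma \ref{lem:start}, the proposition gives $\gamma'>0$ such that
\begin{equation}\label{eq:final}
E\setminus G_\infty\text{ has measure at most }\eta^{\gamma'}.
\end{equation}

\section{Physical Measures}\label{sec:phys}
We use three results from smooth ergodic theory.
\begin{itemize}
\item[(S1)] For a $C^\infty$ diffeomorphism of a closed surface, almost every point $z$ with $\limsup_n\frac1n\log\|DF^n(z)\|>0$ lies in the basin of an ergodic SRB measure, whose positive exponent equals this $\limsup$ \cite{Bu}.
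\item[(S2)] The conditional measures of an SRB measure are equivalent to arc length on unstable manifolds \cite{LY}.
\item[(S3)] Given $\chi>0$ and a $C^\infty$-bounded set of maps, there is $r_*>0$ such that, for each map $F$ in the set and each compact $C^\infty$ arc $\gamma$ with $\sup_{n\ge0}\operatorname{diam}F^n(\gamma)\le r_*$, we have $\limsup_n\frac1n\log\operatorname{length}F^n(\gamma)\le\chi/2$. This is Yomdin's local volume estimate \cite{Yo}.
\end{itemize}
An embedding of a closed disc extends to a diffeomorphism of the sphere, so (S1) applies to $F|_Q$. In Sections \ref{sec:exp} and \ref{sec:uniq} we assume $a\in G_\infty$.

\subsection{Positive exponents}\label{sec:exp}

\begin{proposition}\label{prop:exp}
Almost every $z\in Q$ satisfies $\limsup_n\frac1n\log\|DF^n(z)\|\ge\chi$.
\end{proposition}
\begin{proof}
Let $Z_t\subset F(Q)$ be the set of points whose itinerary, with $N=\infty$, stops at time $t$. Their first $t$ iterates form a $\kappa$-regular segment, whose last point has a $(t,\kappa)$-expanding image and satisfies $|\Delta_t|\le e^{-\lambda At/2}$. These conditions define a Borel set. By Lemma \ref{lem:curve} with $m=t$, this set meets the horizontal segment of radius $C^{-t}$ about any of its points in length at most $Ce^{-\lambda At/2}$. Hence $Z_t$ has area at most $C^te^{-\lambda At/2}$.

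Given $z\in Q$, start an itinerary at $F(z)$ or $F^2(z)$; at least one of these has $\ell_0\ge\rho$. Whenever an itinerary stops, start a new one at the next point of the orbit. Let $t_1,t_2,\dots$ be the durations of the successive itineraries. By (U), the $(i+1)$-th starting point is $(cAt_i,\kappa)$-expanding. So Lemma \ref{lem:itin}(3) gives $2t_{i+1}+1>cAt_i$. The durations therefore grow geometrically, and the $(i+1)$-th itinerary starts at a time $s\le Ct_{i+1}/A$.

If there are infinitely many restarts, then $z$ lies in $\bigcup_{s\le Ct/A}F^{-s}(Z_t)$ for infinitely many $t$. Since $|\det DF|\ge\eta^q$ and $\log(1/\eta)\le A^{3/2}$, this union has area at most
\[
\exp\big(t(CA^{1/2}-\lambda A/2)\big)\le e^{-t}.
\]
By the Borel--Cantelli lemma, almost every $z$ has an iterate whose itinerary never stops. Lemma \ref{lem:itin}(1) finishes the proof.
\end{proof}

By (S1), almost every point of $Q$ lies in the basin of an ergodic SRB measure with exponent at least $\chi$. These measures are hyperbolic, since $|\det DF|<1$.

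\subsection{Uniqueness}\label{sec:uniq}
We combine the long stable leaves of \cite{BC,BV} with a crossing argument in the spirit of \cite{RRTU}. Let $Z$ be the set of $\zeta\in F(Q)$ with $\|DF^k(\zeta)\|\ge1$ for all $k$.

\begin{lemma}\label{lem:leaves}
Through each $\zeta\in Z$ passes a $C^1$ graph $\mathcal W(\zeta)=\{x=h_\zeta(y):|y|\le\eta\}$, with $|h_\zeta'|\le C\eta$, whose tangent vectors are exponentially contracted. For $\zeta,\zeta'\in Z$, the values of $|h_\zeta(y)-h_{\zeta'}(y)|$ at any two heights $y$ are within a factor $2$ of each other.
\end{lemma}
\begin{proof}
If $\zeta$ is $(k,1/2)$-expanding, then $1\le\|DF^{k+1}(\zeta)\|\le(1+C\eta)|w_{k+1}|+C\eta$ by Lemma \ref{lem:fut}. By induction $|w_k|\ge1/2$ for all $k$. Lemma \ref{lem:lin} then gives $\|B(i,j)\|\le C^{i+1}|w_j|$ along the orbit of $\zeta$.

Let $\mathcal W_k$ be the integral curve of $(-s_k,1)$ through $\zeta$, over $|y|\le\eta$. Thus $\mathcal W_0$ is vertical. Suppose that $\mathcal W_k$ is defined and consists of $(k,1/8)$-expanding points. By Lemma \ref{lem:fut}, $F^i(\mathcal W_k)$ has length at most $3\eta(C\eta)^i$ for $i\le k$. By \eqref{eq:duh}, each point of $\mathcal W_k$ satisfies
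\[
|w_j'-w_j|\le|w_j|\sum_{i\ge0}C^{i+1}\eta(C\eta)^i\le|w_j|/2\qquad(j\le k+1).
\]
So the $C^{-k-1}$-neighbourhood of $\mathcal W_k$ consists of $(k+1,1/8)$-expanding points. By Lemma \ref{lem:fut} and Gronwall's inequality, $\mathcal W_{k+1}$ is defined and lies within $C\eta(C\eta)^k$ of $\mathcal W_k$. The curves converge in $C^1$ to a graph $\mathcal W(\zeta)$ tangent to $(-s,1)$, where $s=\lim s_k$. This vector is exponentially contracted.

Take two points on such leaves, at a small distance $\ell$, and choose $k\ge1$ with $C^{-k-1}<\ell\le C^{-k}$. Lemma \ref{lem:fut} applies to $s_k$ on the segment joining them. So their values of $s$ differ by at most $C\eta\ell+(C\eta)^k\le\ell$. Thus $s$ is $1$-Lipschitz on the union of the leaves, and Gronwall's inequality gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:uniq}
There is at most one ergodic SRB measure in $Q$ with exponent at least $\chi$.
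\end{proposition}
\begin{proof}
Let $\mu_1,\mu_2$ be two such measures. By (S2), each $\mu_i$ has an unstable arc $\gamma_i$ on which almost every point lies in the basin of $\mu_i$ and has exponent at least $\chi$ along the arc. By (S3), some iterate of $\gamma_i$ has diameter larger than $r_*$. Its projection to the $x$-axis has length at least $r_*/2$.

By (Q3) and compactness, each component of $\Lambda$ is covered by an image of this projection under $g$, within a time bounded independently of $U$ and $\eta$. Fix a small $r'>0$. For $U$ and $\eta$ small we obtain:
\begin{itemize}
\item[(i)] Each component of $\Lambda$, with the $r'/2$-neighbourhood of its endpoints removed, is covered by the projection of some iterate of $\gamma_i$.
\item[(ii)] Consequently $\mu_i$ is supported in the trapping region $\mathcal N\times[-1,1]$, and so in the set where $\operatorname{dist}(x,\Lambda)\le r'$.
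\end{itemize}

The maximal ergodic theorem, applied to the logarithm of the unstable derivative, gives $\mu_1(Z)\ge\chi/\log M$. The endpoints of $\Lambda$ are not periodic. So if $r'$ is small, the set where $\operatorname{dist}(x,\partial\Lambda)\le r'$ has such long return times near each endpoint that its $\mu_1$-measure is less than $\chi/\log M$. By (ii), there is then a set $Z_1\subset Z$ of positive $\mu_1$-measure, contained in the basin of $\mu_1$, which lies over one component of $\Lambda$ at distance more than $r'$ from its endpoints.

Define $\varphi=h_\zeta(0)$ on $\mathcal W(\zeta)$. By Lemma \ref{lem:leaves}, $\varphi$ is well defined and Lipschitz on the union of the leaves. It is bi-Lipschitz along short arcs transverse to the leaves. The set $Z_1$ has positive length in some unstable arc, and that arc is transverse to the leaves at these points. Hence $\varphi(Z_1)$ has positive measure.

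By (i), an iterate of $\gamma_2$ meets $\mathcal W(\zeta)$ for every $\zeta\in Z_1$. Since $\varphi$ is Lipschitz, it meets these leaves in a set of positive length. The leaves lie in the basin of $\mu_1$, while almost every point of the arc lies in the basin of $\mu_2$. So $\mu_1=\mu_2$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}\label{sec:end}
\emph{Reduction to $Q$.} The box $Q$ can be defined as before for any $a_*\in(-1/4,2)$, typical or not. An orbit of $K^+$ which never enters $Q$ has $x_j<-r$ for all $j\ge1$. In that region $F$ preserves the cone $|\delta y|\le|\delta x|$ and expands $|\delta x|$ by at least $2r-2\eta>1$. So each horizontal line contains at most one point whose orbit stays there. Hence almost every point of $K^+$ enters $Q$.

\emph{Regular parameters.} Let $a_*$ be regular. Take an open neighbourhood $\mathcal O$ of the critical point and of the attracting cycle, with closure in the basin of the cycle. By Ma\~n\'e's theorem \cite[Chapter III]{MS}, $g_{a_*}$ uniformly expands the orbits which avoid $\mathcal O$.

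For $a$ near $a_*$ and $\eta$ small, a sink of $F$ attracts $\mathcal O\times[-1,1]$. Let $K\subset Q$ be the compact set of points whose orbits avoid $\mathcal O\times[-1,1]$. Over $K$, flat vectors stay flat and grow exponentially. If $K$ had positive area, then by (S1) and (S2) it would contain an unstable arc with flat tangents. The iterates of this arc would be flat graphs in $Q$ of unbounded length, which is impossible. So $F$ is regular.

\emph{Proof of Theorem \ref{thmB}.} For typical $a_*$, Propositions \ref{prop:exp} and \ref{prop:uniq} show that $F_a$ is stochastic for all $a\in G_\infty$. By \eqref{eq:final}, the conclusion of the theorem holds on the typical parameters of $E$.

We may take $\eps$ and $\theta$ to be reciprocals of integers. For each pair $(\eps,\theta)$, countably many of the intervals $U$ cover the typical $a_*$ for which this pair was chosen. Each such $a_*$ satisfies \eqref{eq:E}, so it lies in one of the corresponding sets $E$. The regular parameters are covered by countably many of the intervals found above. This gives the sets $E_i$. \qed

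\medskip
\emph{Proof of Theorem \ref{thmA}.} Rescaling $y$ by $\sqrt{|b|}$ turns $H_{a,b}$ into
\[
(x,y)\mapsto(a-x^2\mp\sqrt{|b|}\,y,\ \sqrt{|b|}\,x).
\]
This family is $\eta$-H\'enon-like, with $\eta=4\sqrt{|b|}$ and $q=3$. For a bounded forward orbit, $L=\limsup|x_j|$ satisfies $L^2\le|a|+(1+|b|)L$, so the orbit eventually stays in $\mathbb B$. Part (1) follows from Theorem \ref{thmB}, since finitely many $E_i$ cover all but an arbitrarily small measure.

For part (2), note that the set of $(a,b)$ with $a\in E\setminus G_\infty$ is a countable union of projections of Borel sets, and so is Lebesgue measurable. By \eqref{eq:final} and Fubini's theorem, its part with $|b|\le2^{-j}$ has area at most $C2^{-j(1+\gamma'/2)}$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $a\in E$ the slice over $a$ of this part has measure at most $2^{-j(1+\gamma'/4)}$ for all large $j$. This gives part (2) with any $\gamma<\gamma'/4$. \qed

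\end{document}
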